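\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand\m{\mathfrak m}
\newcommand\n{\mathfrak n}
\newcommand\p{\mathfrak p}
\newcommand\q{\mathfrak q}
\newcommand\lt{\otimes^{\mathbf L}}
\DeclareMathOperator\Tor{Tor}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Supp{Supp}
\DeclareMathOperator\hgt{ht}
\DeclareMathOperator\pd{pd}

\title{On the torsion in tensor powers over a regular ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $R$ be a regular domain of finite dimension $d\geq1$ and let $M$ be a finitely generated module over an $R$-algebra essentially of finite type. If the $d$-th tensor power of $M$ over $R$ is torsion-free, then $M$ is flat over $R$. This proves a conjecture of Vasconcelos over every regular base, including the ramified ones of mixed characteristic. If $R$ contains $\mathbb Q$, then the algebra may be any Noetherian ring.
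\end{abstract}

\section{Introduction}

Recall that the $n$-th \emph{tensor power} of a module $M$ over a domain $R$ is the product $M^{\otimes n}:=M\otimes_R\dots\otimes_RM$ of $n\geq1$ copies of $M$. Tensor powers and torsion will always be taken over the base ring $R$, even when a larger ring acts on $M$. The tensor powers of a flat module are flat, whence torsion-free. Over a regular ring there is a converse: a finitely generated module over a regular local ring of dimension $d\geq1$ is free as soon as its $d$-th tensor power is torsion-free. Auslander \cite{Aus} proved this for unramified rings, and Lichtenbaum \cite{Lic} removed that restriction by proving the rigidity of Tor over all regular local rings.

To test the flatness of a morphism, one needs such a criterion for modules which are only finitely generated over an $R$-algebra. In \cite{Vas}, Vasconcelos obtained it for algebras of finite type over a two-dimensional base, and conjectured that it holds in every dimension. Over smooth complex varieties, the conjecture was proved by Galligo and Kwieci\'nski \cite{GK} under an equidimensionality assumption, and by Adamus, Bierstone and Milman \cite{ABM} without it. The strongest result known to us is due to Avramov and Iyengar \cite{AI}, who treat modules over algebras essentially of finite type when $R$ is essentially smooth over a field. We prove the conjecture with no condition on the regular ring.

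\begin{thm}\label{T:main}
Let $R$ be a regular domain, $A$ an $R$-algebra essentially of finite type and $M$ a finitely generated $A$-module. If $M^{\otimes n}$ is torsion-free, then $M_\q$ is flat over $R_\q$ for every prime ideal $\q$ of $R$ of height at most $n$. In particular, if $n\geq\dim R$, then $M$ is flat over $R$ if, and only if, $M^{\otimes n}$ is torsion-free.
\end{thm}

Of the finiteness of $A$ over $R$, we use only what it says about residue fields. Call a field extension $k\subset K$ \emph{almost separable} if $K$ is finite over an intermediate field which is separable, not necessarily algebraic, over $k$.

\begin{thm}\label{T:noeth}
The conclusions of Theorem~\ref{T:main} hold for every Noetherian $R$-algebra $A$ such that all residue field extensions of $R\to A$ are almost separable. In particular, if $R$ contains $\mathbb Q$, then they hold for every Noetherian $R$-algebra.
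\end{thm}

So in equal characteristic zero the test applies, with ordinary tensor products, to homomorphisms of complete, analytic or affinoid algebras, although the ring $A^{\otimes n}$ need not be Noetherian. Both theorems depend on the following non-vanishing result.

\begin{thm}\label{T:gap}
Let $S$ be a regular local ring of dimension $d$ and let $N_1,\dots,N_n$ be non-zero finitely generated $S$-modules. Then
\[
\Ext^j_S(N_1\lt_S\dots\lt_SN_n,S)\neq0
\qquad\text{whenever}\quad d\leq j\leq\pd N_1+\dots+\pd N_n.
\]
\end{thm}

Our starting point is an observation made by Schoutens \cite[Theorem 2.2]{Sch} in his study of the absolute integral closure. An algebra over a Noetherian local ring is cyclically pure if its closed fiber is non-zero and its first Betti number is zero. The algebra need not be finite, because the proof works modulo primary ideals and then appeals to Krull's Intersection Theorem. In Section~\ref{s:pure} we apply this argument to maps of modules, and use it to find flat pure submodules of $M$. Factoring out a pure submodule cannot create torsion in a tensor power. In this way we reduce to a finitely generated module over a regular local ring of the same dimension as $R$. The pattern of the reduction is the d\'evissage of Raynaud and Gruson \cite{RG}.

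Auslander's theorem does not finish the proof, since the new module may have torsion over the new ring while having none over $R$. The case $j=d$ of Theorem~\ref{T:gap} takes its place. To prove that theorem, we borrow Lichtenbaum's device of presenting $S$ as a hypersurface and comparing partial Euler characteristics. We need these for cohomology in degrees beyond the dimension, and for complexes instead of modules. The required positivity is established in Section~\ref{s:gap}.

\section{Betti numbers and pure quotients}\label{s:pure}

A map of $R$-modules is \emph{pure} if it is injective after tensoring with any $R$-module. The first lemma adapts \cite[Theorem 2.2]{Sch}, which concerns the case where $L=R$ and $F$ is an algebra. Related criteria can be found in \cite{RG}.

\begin{lem}\label{L:pure}
Let $(R,\m,k)\to C$ be a local homomorphism of Noetherian local rings, $L$ a finitely generated $C$-module and $L\to F$ a map of $R$-modules. If $\Tor^R_1(F,k)=0$ and $L/\m L\to F/\m F$ is injective, then $L\to F$ is pure over $R$.
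\end{lem}
\begin{proof}
We must show that $X\otimes_RL\to X\otimes_RF$ is injective for every finitely generated $R$-module $X$. If $X$ has finite length, we induct on the length, using an exact sequence $0\to X'\to X\to k\to0$. An element of the kernel vanishes in $k\otimes L$, and so it comes from some $u\in X'\otimes L$. Since $\Tor_1^R(F,k)=0$, the map $X'\otimes F\to X\otimes F$ is injective. Hence $u$ vanishes in $X'\otimes F$, and $u=0$ by induction.

For general $X$, the case just treated puts the kernel inside $\m^t(X\otimes L)$ for all $t$. As $X\otimes L$ is finitely generated over $C$, the kernel is zero by Krull's Intersection Theorem.
\end{proof}

Call an $R$-module a \emph{descendant} of $M$ if it is obtained from $M$ by finitely many steps of the following two kinds.
\begin{enumerate}
\item[(a)] If $M$ is a module over an $R$-algebra $A$ and $A\to A'$ is flat, replace $M$ by $M\otimes_AA'$.
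\item[(b)] If $L\subset M$ is a pure $R$-submodule, replace $M$ by $M/L$.
\end{enumerate}

\begin{lem}\label{L:desc}
Let $R$ be a domain and let $N$ be a descendant of $M$. If $M^{\otimes n}$ is torsion-free, then so is $N^{\otimes n}$. If $M_\q$ is flat for some prime ideal $\q$ of $R$, then so is $N_\q$.
\end{lem}
\begin{proof}
In case (a), the module $N^{\otimes n}$ is the base change of $M^{\otimes n}$ along the flat map $A^{\otimes n}\to A'^{\otimes n}$, and $\Tor^R_1(N,X)=\Tor^R_1(M,X)\otimes_AA'$ for every $R$-module $X$. Both assertions follow.

In case (b), purity makes $\Tor_1^R(M,X)\to\Tor_1^R(N,X)$ surjective for every $X$. This gives the assertion on flatness. Taking $X=R/aR$, it also shows that the quotient of a torsion-free module by a pure submodule is torsion-free. Now each surjection $M^{\otimes i}\otimes N^{\otimes(n-i)}\to M^{\otimes(i-1)}\otimes N^{\otimes(n-i+1)}$ has a pure kernel, so we may replace the factors one at a time.
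\end{proof}

\begin{thm}\label{T:dev}
Let $(R,\m,k)\to A$ be a local homomorphism of Noetherian local rings whose residue field extension is almost separable. Let $M$ be a finitely generated $A$-module which is not flat over $R$. Then there is a flat local homomorphism $R\to R'$ of Noetherian local rings such that $R'/\m R'$ is a separable field extension of $k$ and some finitely generated non-free $R'$-module is a descendant of $M$.
\end{thm}
\begin{proof}
Completing $A$ is a step of type (a), and by faithful flatness $M$ stays non-flat. So assume that $A$ is complete. Its residue field is finite over a separable extension $k_0$ of $k$. Choose a complete Noetherian local ring $R_0$, flat over $R$, with $R_0/\m R_0=k_0$; see \cite[$0_{\rm III}$, 10.3.1]{EGA}. Since $k_0$ is separable over $k$, the $R$-algebra $R_0$ is formally smooth in the $\m$-adic topology \cite[Theorems 26.9 and 28.10]{Mats}. Hence the inclusion of residue fields lifts to a local $R$-algebra homomorphism $R_0\to A$.

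We keep $R_0$ fixed and induct on $r:=\dim M/\m M$, allowing $A$ to be any complete Noetherian local $R_0$-algebra with residue field finite over $k_0$. Put $C:=R_0[[z_1,\dots,z_r]]$ and map it to $A$ by sending the variables to a system of parameters of $M/\m M$. Then $M$ is finitely generated over $C$ by \cite[Theorem 8.4]{Mats}. The ring $C/\m C=k_0[[z_1,\dots,z_r]]$ is a domain, and remains one after any finite extension of $k_0$. So its field of fractions is separable over $k_0$, whence over $k$. Put $C':=C_{\m C}$ and $F:=M\otimes_CC'$. If $F$ is not free over $C'$, we are done, with $R':=C'$. This is always the case when $r=0$, for then $F=M$.

Otherwise, choose a finitely generated free $C$-module $L$ and a map $L\to M$ which becomes an isomorphism over $C'$. Then $F\cong L\otimes_CC'$ is flat over $R$. Moreover, $L/\m L\to F/\m F$ is injective, because $C/\m C$ is a domain. By Lemma~\ref{L:pure}, the composition $L\to M\to F$ is pure over $R$, and therefore so is $L\to M$. Thus $M_1:=M/L$ is a descendant of $M$. It is not flat over $R$, since $L$ is flat and $M$ is not. Finally, $M_1\otimes_CC'=0$, so that the $C$-module $M_1/\m M_1$ has dimension less than $r$. The induction hypothesis applies to $C$ and $M_1$.
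\end{proof}

\section{Koszul complexes and gaps in cohomology}\label{s:gap}

In this section, a \emph{complex} is a bounded cochain complex of finitely generated modules over a Noetherian ring. It is \emph{free} if its terms are. Call a complex $Z$ \emph{gapless} if, for every prime ideal $\p$ and every $j>\hgt\p$,
\[
H^j(Z)_\p\neq0\quad\Longrightarrow\quad H^{j-1}(Z)_\p\neq0.
\]
Flat base change preserves this property, since under a flat map a prime ideal has at least the height of its contraction.

Suppose that the ring is local and that $H^j(Z)$ has finite length for all $j\geq i$. Writing $\ell$ for length, put
\[
\chi^i(Z):=\sum_{j\geq i}(-1)^{j-i}\ell(H^j(Z)).
\]
We say that $Z$ is \emph{positive in degree $i$} if either $\chi^i(Z)>0$, or $H^j(Z)=0$ for all $j\geq i$.

Let $K(t;Z)$ be the cohomological Koszul complex of a ring element $t$ on $Z$, so that there are exact sequences
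\begin{equation}\label{eq:kos}
0\to H^{j-1}(Z)/tH^{j-1}(Z)\to H^j(K(t;Z))\to(0:_{H^j(Z)}t)\to0.
\end{equation}
For a tuple $\mathbf t=(t_1,\dots,t_c)$, the complex $K(\mathbf t;Z)$ is defined by iteration. Nakayama's Lemma and \eqref{eq:kos} give
\begin{equation}\label{eq:supp}
\Supp H^j(Z)\cap V(\mathbf t)\subset\Supp H^{j+c}(K(\mathbf t;Z)).
\end{equation}

\begin{lem}\label{L:kos}
If $Z$ is gapless, then so is $K(\mathbf t;Z)$.
\end{lem}
\begin{proof}
We may assume that $\mathbf t$ is a single element $t$ in the maximal ideal of a local ring $B$, and we need only check the condition at the maximal ideal. Suppose $H^i(K(t;Z))=0$ with $i\geq\dim B$. By \eqref{eq:kos}, we have $H^{i-1}(Z)=0$, and $t$ is injective on $H^i(Z)$. Every non-maximal prime ideal has height less than $i$, so $H^i(Z)$ has finite length, as $Z$ is gapless. Since $t$ is injective on it, it is zero. Using gaplessness once more, we get $H^{i+1}(Z)=0$. Hence $H^{i+1}(K(t;Z))=0$ by \eqref{eq:kos}.
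\end{proof}

The next argument is modelled on the classical one for partial Euler characteristics of Koszul homology \cite[Chapter IV, Appendix II]{Ser}.

\begin{lem}\label{L:pos}
Let $B$ be a regular local ring, $\mathbf t$ a $c$-tuple in its maximal ideal and $Z$ a gapless complex. Let $i>\dim B$, and assume that $H^j(K(\mathbf t;Z))$ has finite length for all $j\geq i$. If $Z_\p$ is positive in degree $i-c$ for every prime ideal $\p$ of height $\dim B-c$, then $K(\mathbf t;Z)$ is positive in degree $i$.
\end{lem}
\begin{proof}
By \eqref{eq:supp}, the modules $H^j(Z)$ with $j\geq i-c$ have dimension at most $c$. So they have finite length at the primes $\p$ in question, and the hypothesis makes sense.

We induct on $c$, the case $c=0$ being the hypothesis. Put $t:=t_c$, $K':=K(t_1,\dots,t_{c-1};Z)$ and $H^j:=H^j(K')$. For $j\geq i-1$, the module $H^j/tH^j$ has finite length by \eqref{eq:kos}, so that $\dim H^j\leq1$. Both sides of the formula
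\[
\ell(H^j/tH^j)-\ell(0:_{H^j}t)=\sum_\q\ell(B/(\q+tB))\,\ell(H^j_\q)
\]
are additive, so a prime filtration of $H^j$ shows that it holds. Here $\q$ runs over the primes with $\dim B/\q=1$ and $t\notin\q$. Combining this with \eqref{eq:kos}, we get
\begin{equation}\label{eq:chi}
\chi^i(K(\mathbf t;Z))=\ell(0:_{H^{i-1}}t)+\sum_\q\ell(B/(\q+tB))\,\chi^{i-1}(K'_\q).
\end{equation}
Each $K'_\q$ is positive in degree $i-1$. Indeed, it is exact unless $\q$ contains $t_1,\dots,t_{c-1}$, and in that case the induction hypothesis applies over $B_\q$, which has dimension $\dim B-1$. So all terms on the right of \eqref{eq:chi} are non-negative.

Suppose that they are all zero. Then $H^{i-1}_\q=0$ for all $\q$, so that $H^{i-1}$ has finite length. Since $t$ is injective on it, $H^{i-1}=0$. But $K'$ is gapless by Lemma~\ref{L:kos} and $i-1\geq\dim B$, whence $H^j=0$ for all $j\geq i-1$. By \eqref{eq:kos}, we get $H^j(K(\mathbf t;Z))=0$ for all $j\geq i$.
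\end{proof}

For the rest of this section, let $D$ be a complete discrete valuation ring with uniformizer $\pi$. Put $T:=D[[\mathbf x]]$ and $B:=D[[\mathbf x,\mathbf y]]$, where $\mathbf x$ and $\mathbf y$ are $d$-tuples of variables. There are two flat maps $T\to B$, given by $\mathbf x\mapsto\mathbf x$ and $\mathbf x\mapsto\mathbf y$. We denote base change along them by $(-)_{\mathbf x}$ and $(-)_{\mathbf y}$, and the two contractions of a prime ideal $\p$ of $B$ by $\p_1$ and $\p_2$. For finitely generated $T$-modules $H$ and $H'$, put
\[
\tau_r(H,H'):=\Tor^B_r(H_{\mathbf x},H'_{\mathbf y}).
\]

\begin{lem}\label{L:ext}
We have $\tau_r(H,H')=0$ for $r\geq2$, and $\hgt\p_1+\hgt\p_2\leq\hgt\p+1$ for every prime ideal $\p$ of $B$. If equality holds and if $H_{\p_1}$ and $H'_{\p_2}$ are non-zero of finite length, then $\tau_1(H,H')_\p\neq0$.
\end{lem}
\begin{proof}
If $\pi$ is injective on $H$, then $(\mathbf y,\pi)$ is a regular sequence on $H_{\mathbf x}=H[[\mathbf y]]$. This module is then flat over $D[[\mathbf y]]$ by the Local Flatness Criterion \cite[Theorem 22.3]{Mats}. Applying this to a first syzygy, we see that in general $H_{\mathbf x}$ has flat dimension at most one over $D[[\mathbf y]]$. This proves the first assertion.

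Now let $H_{\p_1}$ and $H'_{\p_2}$ be non-zero of finite length; for instance, take $H=T/\p_1$ and $H'=T/\p_2$. Extend their minimal free resolutions to $B_\p$ and tensor them together. The result is a minimal free complex of length $h:=\hgt\p_1+\hgt\p_2$ whose $r$-th homology is $\tau_r(H,H')_\p$. Deleting its term of degree zero leaves a minimal resolution, so $h-1\leq\dim B_\p$. If $\tau_1(H,H')_\p=0$, then the whole complex is a minimal resolution, so $h\leq\dim B_\p$.
\end{proof}

Let $X$ and $X'$ be free complexes over $T$, and put
\[
Z:=X_{\mathbf x}\otimes_BX'_{\mathbf y},\qquad
U^j_r:=\bigoplus_{a+b=j}\tau_r(H^a(X),H^b(X')).
\]
By Lemma~\ref{L:ext}, the K\"unneth spectral sequence has only two columns. It therefore yields exact sequences
\begin{equation}\label{eq:kun}
0\to U_0^j\to H^j(Z)\to U_1^{j+1}\to0.
\end{equation}
Note that $(U^j_0)_\p\neq0$ if, and only if, $H^a(X)_{\p_1}$ and $H^b(X')_{\p_2}$ are both non-zero for some $a,b$ with $a+b=j$. In particular, $\Supp U_1^j\subset\Supp U_0^j$.

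\begin{lem}\label{L:box}
If $X$ and $X'$ are gapless, then so is $Z$. Moreover, if $j>\hgt\p+1$ and $(U_0^j)_\p\neq0$, then $(U_0^{j-1})_\p\neq0$.
\end{lem}
\begin{proof}
Suppose that $j>\hgt\p$, that $(U_0^j)_\p\neq0$ and that $(U_0^{j-1})_\p=0$. We claim that $j=\hgt\p+1$ and $(U_1^j)_\p\neq0$. Choose $a+b=j$ with $H^a(X)_{\p_1}$ and $H^b(X')_{\p_2}$ non-zero. Then $H^{a-1}(X)_{\p_1}=0$. As $X$ is gapless, every prime ideal in the support of $H^a(X)_{\p_1}$ has height at least $a$. The same goes for $X'$ and $b$. Hence
\[
\hgt\p+1\leq j=a+b\leq\hgt\p_1+\hgt\p_2\leq\hgt\p+1,
\]
and equality holds throughout. So $a=\hgt\p_1$ and $b=\hgt\p_2$, which forces $H^a(X)_{\p_1}$ and $H^b(X')_{\p_2}$ to have finite length. The claim now follows from Lemma~\ref{L:ext}, and it contains the second assertion.

To prove the first, let $H^j(Z)_\p\neq0$ with $j>\hgt\p$. By \eqref{eq:kun}, one of $(U^j_0)_\p$ and $(U_0^{j+1})_\p$ is non-zero, and by the second assertion the former is. By the claim, $(U_0^{j-1})_\p$ or $(U_1^j)_\p$ is non-zero. Either way, $H^{j-1}(Z)_\p\neq0$ by \eqref{eq:kun}.
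\end{proof}

\section{Proofs}

We will use two theorems from intersection theory. Let $H$ and $H'$ be non-zero finitely generated modules over a regular local ring $S$, such that $H\otimes_SH'$ has finite length. Serre's \emph{dimension inequality} \cite[Chapter V]{Ser} states that $\dim H+\dim H'\leq\dim S$. The \emph{vanishing theorem} of Roberts \cite{Rob} and Gillet--Soul\'e \cite{GS} states that $\sum_r(-1)^r\ell(\Tor^S_r(H,H'))=0$ when this inequality is strict.

\subsubsection*{Proof of Theorem~\ref{T:gap}}
Let $Y_i$ be the dual of the minimal free resolution of $N_i$. It is gapless, since $\Ext^j_S(N_i,S)_\p=0$ for $j>\hgt\p$. The modules in the theorem are the cohomology modules of $Y_1\otimes\dots\otimes Y_n$. The one in the top degree $\sum\pd N_i$ is non-zero by Nakayama's Lemma. So it suffices to show that over a regular local ring, the tensor product $W:=Y\otimes_SY'$ of two gapless free complexes is gapless.

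We induct on $d=\dim S$, so that only the maximal ideal has to be considered. Assume that $H^i(W)=0$ for some $i\geq d$. We must show that $H^{i+1}(W)=0$, and for this we may assume that $S$ is complete. By the induction hypothesis, $H^j(W)$ has finite length for all $j\geq i$.

By Cohen's Structure Theorem, $S=T/fT$ with $T=D[[\mathbf x]]$ as in Section~\ref{s:gap} and $f\neq0$. (If $S$ contains a field, take $D$ to be a power series ring in one variable over a coefficient field, and $f=\pi$.) Put $Q^j:=H^j(Y\lt_TY')$. Tensoring the change of rings triangle $Y[1]\to Y\lt_TS\to Y\to Y[2]$ with $Y'$ gives a long exact sequence
\[
\dots\to H^{j+1}(W)\to Q^j\to H^j(W)\to H^{j+2}(W)\to Q^{j+1}\to\cdots.
\]
Hence $Q^j$ has finite length for $j\geq i$. Since $H^i(W)=0$, the module $Q^i$ is a quotient of $H^{i+1}(W)$. Counting lengths in the part of the sequence after $H^i(W)$ then gives
\begin{equation}\label{eq:lic}
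\ell(Q^i)\leq\ell(H^{i+1}(W))=\sum_{j\geq i+1}(-1)^{j-i-1}\ell(Q^j).
\end{equation}

Choose free complexes $X$ and $X'$ over $T$ which are quasi-isomorphic to $Y[-1]$ and $Y'[-1]$. They are gapless, because degrees and heights have both gone up by one. Form $Z$ and $U^j_r$ over $B=D[[\mathbf x,\mathbf y]]$ as before. Put $\mathbf t:=\mathbf x-\mathbf y$ and $K:=K(\mathbf t;Z)$. As $\mathbf t$ is $B$-regular and $Z/\mathbf tZ=X\otimes_TX'$, we have
\[
H^{j+d+2}(K)=Q^j.
\]
So \eqref{eq:lic} says that $\chi^{i+d+2}(K)\leq0$. We will show that $K$ is positive in degree $i+d+2$. It then follows that $Q^j=0$ for all $j\geq i$, whence $H^{i+1}(W)=0$ by \eqref{eq:lic}, as required.

The complex $Z$ is gapless by Lemma~\ref{L:box}, and $i+d+2>2d+1=\dim B$. By Lemma~\ref{L:pos}, it remains to show that $Z_\p$ is positive in degree $i+2$, for each prime ideal $\p$ of $B$ of height $d+1$.

Let $j\geq i+2$. By \eqref{eq:supp} and \eqref{eq:kun}, the support of $U_0^j$ meets $V(\mathbf t)$ at most in the closed point. In particular, $(U_0^j)_\p$ has finite length. Let $H:=H^a(X)$ and $H':=H^b(X')$, where $a+b=j$, and suppose $\tau_0(H,H')_\p\neq0$. Both $H$ and $H'$ are $S$-modules, and $H\otimes_SH'=\tau_0(H,H')/\mathbf t\tau_0(H,H')$ has finite length. The dimension inequality over $S$ gives $\dim H+\dim H'\leq d$. So the codimensions of $H$ and $H'$ over $T$ add up to at least $d+2$. By flatness of the two maps $T\to B$, we get
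\[
\dim(H_{\mathbf x})_\p+\dim(H'_{\mathbf y})_\p\leq2(d+1)-(d+2)<\dim B_\p.
\]
By the vanishing theorem over $B_\p$ and Lemma~\ref{L:ext}, the modules $\tau_0(H,H')_\p$ and $\tau_1(H,H')_\p$ have the same length.

Therefore $(U_0^j)_\p$ and $(U_1^j)_\p$ have the same length $u_j$, for every $j\geq i+2$. By \eqref{eq:kun},
\[
\chi^{i+2}(Z_\p)=\sum_{j\geq i+2}(-1)^{j-i}(u_j+u_{j+1})=u_{i+2}\geq0.
\]
If $u_{i+2}=0$, then $u_j=0$ for all $j\geq i+2$ by the second assertion of Lemma~\ref{L:box}, since $i+2\geq\hgt\p+1$. In that case $H^j(Z)_\p=0$ for all $j\geq i+2$. Hence $Z_\p$ is positive in degree $i+2$.
\qed

\medskip
The next lemma translates Theorem~\ref{T:gap} into a statement about torsion.

\begin{lem}\label{L:loc}
Let $(R,\m)$ be a regular local ring of dimension $d$ and put $E:=H^d_\m(R)$. Let $G$ be a bounded chain complex of flat $R$-modules in non-negative degrees, such that $H_j(G)_\q=0$ for all $j\geq1$ and all primes $\q\neq\m$. Then
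\[
H_d(E\otimes_RG)\cong H^0_\m(H_0(G))\quad\text{and}\quad
H_{d+j}(E\otimes_RG)\cong H_j(G)\ \text{ for } j\geq1.
\]
\end{lem}
\begin{proof}
The \v Cech complex on a system of parameters is a flat resolution of $E$, so $\Tor^R_r(E,-)=H_\m^{d-r}(-)$. Consider the spectral sequence $\Tor_r^R(E,H_j(G))\Rightarrow H_{r+j}(E\otimes G)$. For $j\geq1$, each element of $H_j(G)$ is killed by a power of $\m$. So the only term in row $j$ is $H_j(G)$, in column $r=d$. The row $j=0$ lies in the columns $r\leq d$. Hence all differentials vanish, and the lemma follows.
\end{proof}

Recall also that $E$ is the injective hull of the residue field. So if $G$ is any bounded complex of finitely generated free $R$-modules, then
\begin{equation}\label{eq:dual}
H_j(E\otimes_RG)\cong\Hom_R(\Ext^j_R(G,R),E),
\end{equation}
and this vanishes if, and only if, $\Ext^j_R(G,R)$ does.

\subsubsection*{Proof of Theorem~\ref{T:noeth}}
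Suppose that $M^{\otimes n}$ is torsion-free, but that $M_\q$ is not flat for some $\q$ of height at most $n$. Take such a $\q$ of minimal height and localize at it. We may then assume that $(R,\m,k)$ is local of dimension $d$, with $1\leq d\leq n$, and that $M$ is flat at every prime ideal of $R$ other than $\m$. There is a prime ideal $\p$ of $A$ such that $M_\p$ is not flat over $R$, and it must lie over $\m$.

Apply Theorem~\ref{T:dev} to the $A_\p$-module $M_\p$. We obtain a local ring $R'$, necessarily regular of dimension $d$, and a finitely generated non-free $R'$-module $N$ which is a descendant of $M$. By Lemma~\ref{L:desc}, the module $N^{\otimes n}$ is torsion-free, and $N_\q$ is flat over $R$ for all primes $\q\neq\m$ of $R$.

Let $F$ be the minimal free resolution of $N$ over $R'$. Put $\Lambda:=R'^{\otimes n}$ and $G:=F^{\otimes n}$, so that $G$ is a bounded complex of finitely generated free $\Lambda$-modules with $H_0(G)=N^{\otimes n}$. For $\q\neq\m$, the complex $F_\q$ is an $R$-flat resolution of a flat module, so $G_\q$ has no homology in positive degrees. Lemma~\ref{L:loc} gives
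\begin{equation}\label{eq:zero}
H_d(E\otimes_RG)=H^0_\m(N^{\otimes n})=0.
\end{equation}

The ring $\Lambda/\m\Lambda$ is a tensor power of a separable extension of $k$, and hence is reduced and non-zero. Let $\n$ be a minimal prime of $\m\Lambda$. Then the maximal ideal of $\Lambda_\n$ is $\m\Lambda_\n$, which is finitely generated. So the completion $S$ of $\Lambda_\n$ is a Noetherian local ring, and $S/\m^tS=\Lambda_\n/\m^t\Lambda_\n$ for all $t$; see \cite[Tags 05GG and 05GH]{Sta}. Each of the $n$ natural maps $R'\to S$ is flat modulo every power of $\m$, whence flat by the Local Flatness Criterion. In particular, $S$ is regular of dimension $d$.

Let $N_i$ be the base change of $N$ along the $i$-th of these maps. Then $\pd N_i\geq1$, and $G\otimes_\Lambda S$ represents $N_1\lt_S\dots\lt_SN_n$. Since each element of $E$ is killed by a power of $\m$, we have
\[
E\otimes_R\Lambda_\n=E\otimes_RS=H^d_{\m S}(S).
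\]
Localizing \eqref{eq:zero} at $\n$ and applying \eqref{eq:dual} over $S$, we obtain
\[
\Ext^d_S(N_1\lt_S\dots\lt_SN_n,S)=0.
\]
As $d\leq n\leq\sum\pd N_i$, this contradicts Theorem~\ref{T:gap}.

If $n\geq\dim R$, it follows that $M$ is flat, and the converse was noted in the introduction. The last assertion holds because every field extension in characteristic zero is separable.
\qed

\subsubsection*{Proof of Theorem~\ref{T:main}}
The residue field extensions of $R\to A$ are finitely generated. Each is therefore finite over a purely transcendental extension, and Theorem~\ref{T:noeth} applies.
\qed

\begin{rem}
The exponent cannot be lowered, as is already known for finitely generated modules \cite{Aus}. Let $R$ be a regular local ring of dimension $d\geq2$, and let $M$ be the cokernel of the map $R\to R^d$ given by a regular system of parameters. Then $M$ is free on the punctured spectrum, but not free. The $(d-1)$-th tensor power of its resolution has length $d-1$, so $H^0_\m(M^{\otimes(d-1)})=0$ by Lemma~\ref{L:loc}. Hence $M^{\otimes(d-1)}$ is torsion-free.
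\end{rem}

We do not know whether the condition on residue fields in Theorem~\ref{T:noeth} can be dropped in positive or mixed characteristic. We end with a second consequence of Theorem~\ref{T:gap}. It sharpens the rigidity theorem of Auslander and Lichtenbaum, in that the first Tor need only be inspected at finitely many primes.

\begin{cor}
Let $M$ and $N$ be finitely generated modules over a regular ring $R$. If $\Tor_1^R(M,N)_\p=0$ for every associated prime $\p$ of $M\otimes_RN$, then $\Tor_j^R(M,N)=0$ for all $j\geq1$.
\end{cor}
\begin{proof}
Suppose not, and localize at a prime ideal which is minimal in the support of $\bigoplus_{j\geq1}\Tor_j^R(M,N)$. So $(R,\m)$ is local, say of dimension $d$, and the tensor product $G$ of the minimal free resolutions of $M$ and $N$ satisfies the hypothesis of Lemma~\ref{L:loc}. Since $H_j(G)\neq0$ for some $j\geq1$, that lemma shows that the length $\pd M+\pd N$ of $G$ exceeds $d$. By Theorem~\ref{T:gap} and \eqref{eq:dual}, both $H_d(E\otimes G)$ and $H_{d+1}(E\otimes G)$ are non-zero. By Lemma~\ref{L:loc} again, $\m$ is associated to $M\otimes_RN$ and $\Tor_1^R(M,N)\neq0$, contrary to our assumption.
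\end{proof}

\end{document}
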